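\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\numberwithin{equation}{section}

\newcommand{\nc}{\newcommand}
\nc{\ssec}{\subsection}
\nc{\sssec}{\subsubsection}
\nc{\on}{\operatorname}
\nc{\Bun}{\on{Bun}}
\nc{\Dmod}{\on{D-mod}}
\nc{\Hg}{\on{Higgs}}
\nc{\Hss}{\on{Higgs}^{\on{ss}}}
\nc{\ind}{\on{ind}}
\nc{\gr}{\on{gr}}
\nc{\ch}{\on{ch}}
\nc{\Id}{\on{Id}}
\nc{\RHom}{\on{RHom}}
\nc{\BA}{\mathbb A}\nc{\BC}{\mathbb C}\nc{\BD}{\mathbb D}\nc{\BF}{\mathbb F}
\nc{\BG}{\mathbb G}\nc{\BQ}{\mathbb Q}\nc{\BZ}{\mathbb Z}
\nc{\CA}{\mathcal A}\nc{\CE}{\mathcal E}\nc{\CF}{\mathcal F}\nc{\CH}{\mathcal H}
\nc{\CK}{\mathcal K}\nc{\CL}{\mathcal L}\nc{\CM}{\mathcal M}\nc{\CO}{\mathcal O}
\nc{\CP}{\mathcal P}\nc{\CS}{\mathcal S}
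\nc{\bC}{\mathbf C}
\nc{\fg}{\mathfrak g}\nc{\fc}{\mathfrak c}\nc{\fd}{\mathfrak d}\nc{\fm}{\mathfrak m}

\begin{document}

\title[A converse to quantum geometric Langlands]{A converse to quantum geometric Langlands and the self-dualities of the moduli stack of bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that the category of twisted D-modules on $\Bun_G$, over a curve of genus at least four, determines the curve, and determines the Lie algebra and the level up to S-duality. As a consequence, at an irrational level this category can be self-dual only if the level is a real quadratic number.
\end{abstract}

\maketitle

\section*{Introduction}

\ssec{The question}

\sssec{}
Let $X$ be a smooth projective complex curve and $G$ an almost simple group. Gaitsgory proved in \cite{Ga} that $\Dmod(\Bun_G)$ is equivalent to its dual category. This ``miraculous duality'' was predicted by the geometric Langlands equivalence, which has since been established in the series of papers ending with \cite{GR}. Neither equivalence comes from a map of spaces.

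The category $\Dmod(\Bun_G)$ belongs to a one-parameter family, within which there are further equivalences of this kind. In this paper we ask which members of the family can be equivalent to one another, or to their duals.

\sssec{Levels}
Let $\CL=\det R\Gamma(X,\fg_E)^{-1}$ be the anticanonical bundle of $\Bun_G$. Let $h^\vee$ be the dual Coxeter number and $r\in\{1,2,3\}$ the lacing number. For $\kappa\in\BC$ we write
$$\Dmod_\kappa(\Bun_G(X))$$
for the DG category of D-modules twisted by $\CL^{(\kappa-h^\vee)/2h^\vee}$. Thus $\kappa=0$ is the critical level.

\sssec{S-duality}
There are two known sources of equivalences. Tensoring by a line bundle shifts $\kappa$ by an integer, and all integers occur if $G$ is simply connected. Quantum geometric Langlands duality relates $(G,\kappa)$ to $(\check G,-1/r\kappa)$. For $\kappa\notin\BQ$ the equivalence
\begin{equation}\label{e:S}
\Dmod_\kappa(\Bun_G(X))\simeq\Dmod_{-1/r\kappa}(\Bun_{\check G}(X))
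\end{equation}
is the main theorem of the recent preprint \cite{OA}.

The transformations $\kappa\mapsto\kappa+1$ and $\kappa\mapsto-1/r\kappa$ generate the S-duality group of \cite{KW}. Its elements are represented by the matrices in
$$\Gamma_0(r)\cup S_r\Gamma_0(r),\qquad S_r=\begin{pmatrix}0&-1\\ r&0\end{pmatrix}.$$

\ssec{The results}

\sssec{}
Our main theorem says that there are no coincidences beyond those allowed by this group.

\begin{thm}\label{t:main}
Let $X,X'$ have genus $\geq4$, let $G,G'$ be almost simple, and let $\kappa,\kappa'\in\BC$. Suppose that there is a $\BC$-linear equivalence of DG categories
$$\Phi:\Dmod_\kappa(\Bun_G(X))\simeq\Dmod_{\kappa'}(\Bun_{G'}(X')).$$
Then $X\simeq X'$, and one of the following holds:

\smallskip
\noindent{\em(i)} $\fg'\simeq\fg$ and $\kappa'=\gamma(\kappa)$ for some $\gamma\in\Gamma_0(r)$;

\smallskip
\noindent{\em(ii)} $\fg'\simeq\check\fg$ and $\kappa'=\gamma(\kappa)$ for some $\gamma\in S_r\Gamma_0(r)$.
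\end{thm}

Nothing is assumed about $\Phi$. It need not respect Hecke functors, Whittaker coefficients, holonomicity or filtrations. The proof uses no form of the Langlands equivalence.

\sssec{}
Together with \eqref{e:S}, the theorem gives a complete classification at irrational levels for the groups that are both adjoint and simply connected.

\begin{cor}\label{c:class}
Let $G$ be of type $E_8$, $F_4$ or $G_2$, and let $\kappa\notin\BQ$. An equivalence $\Phi$ as above exists if and only if $X'\simeq X$, $G'\simeq G$, and $\kappa'$ lies in the orbit of $\kappa$ under the S-duality group.
\end{cor}

For other groups, or for rational $\kappa$, we prove only the necessary condition. We do not decide which global forms and which elements $\gamma$ occur.

\sssec{}
We also learn how much of miraculous duality survives the deformation.

\begin{cor}\label{c:dual}
Let $X$ have genus $\geq4$, and let $\kappa\notin\BQ$. If $\Dmod_\kappa(\Bun_G)$ is equivalent to its dual, then $\kappa$ is a real quadratic number. For $G=E_8$ it is equivalent to its dual if and only if $\kappa$ is real quadratic and the ring of multipliers of $\BZ+\BZ\kappa$ has a unit of norm $-1$.
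\end{cor}

The equivalence \eqref{e:S} is used only for the ``if'' parts of these corollaries.

\ssec{Relation to earlier work}

\sssec{}
The model for Theorem~\ref{t:main} is Rieffel's classification of irrational rotation algebras up to Morita equivalence \cite{Ri}. Fourier transforms for twisted D-modules on abelian varieties were constructed by Polishchuk and Rothstein \cite{PR}. An abelian variety is determined by its derived category of untwisted D-modules, by an argument of Arinkin and Favero \cite{Fav}. That argument passes to coherent sheaves on a dual space, and at an irrational level no such description is available.

\sssec{}
We create a center by reducing modulo $p$. This device goes back to Tsuchimoto and to Belov-Kanel and Kontsevich \cite{BK}, and Tikaradze has applied it to derived equivalences of quantized affine varieties. The description of D-modules on $\Bun_G$ in characteristic $p$ is due to Bezrukavnikov--Braverman \cite{BB} and Chen--Zhu \cite{CZ}. Travkin \cite{Tr} constructed a generic quantum equivalence for $GL_n$ in that setting. Recovering the curve from the Hitchin discriminant is a standard method in Torelli theorems for moduli of bundles; see \cite{Fr} and the references there.

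\ssec{Structure of the paper}

\sssec{}
An equivalence is not a finite amount of data, so there is no formal reason why it should survive reduction modulo $p$. Sections~\ref{s:higgs}--\ref{s:p} show that it does, over the generic point of the Hitchin base. The key observation is Proposition~\ref{p:nilp}: preservation of compactness forces a nilpotence property of the kernel.

\sssec{}
The outcome is a derived equivalence between generic Hitchin fibers. In Section~\ref{s:curve} we recover the curve and the Weyl group from it. In Section~\ref{s:level} we attach to it a matrix, which lies in the S-duality group because of the way the fibers degenerate. We compare this matrix with one that does not depend on $p$, and obtain $\kappa'\equiv\gamma(\kappa)$ modulo $p$.

\ssec{Conventions}
For DG categories and D-modules on stacks we follow \cite{DG1,DG2}. We denote the genus by $g$ and put $N=\dim\Bun_G$. A prime marks the objects attached to $(X',G',\kappa')$. A \emph{chart} of a stack is a smooth surjection from an affine scheme.

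\section{D-modules and Higgs bundles}\label{s:higgs}

\ssec{Truncations}

\sssec{}
Let $\mu$ be a rational coweight with $\langle\alpha_i,\mu\rangle\geq2g-2$ for all simple roots. The open substack $j:U\hookrightarrow\Bun_G$ of bundles with Harder--Narasimhan coweight $\leq\mu$ will be called a \emph{truncation}.

By \cite[Theorem 9.1.2]{DG2}, the functor $j_!$ is defined on all of $\Dmod_\kappa(U)$. Hence $\Dmod_\kappa(\Bun_G)$ is compactly generated, and its compact objects are the $!$-extensions of compact objects on truncations.

The proof in \cite{DG2} is written without a twisting. It reduces to a local statement about the fixed locus of a contracting $\BG_m$-action. There, either the twisting is locally trivial, or the fixed locus carries no equivariant twisted D-modules. So the proof applies for every $\kappa$.

\sssec{}\label{sss:outside}
Let $E\notin U$ have Harder--Narasimhan coweight $\lambda$. The Cartan matrix is positive definite, so there is an $i$ with $\langle\omega_i,\lambda-\mu\rangle>0$ and $\langle\alpha_i,\lambda-\mu\rangle>0$. Consider the corresponding reduction of $E$ to a maximal parabolic. All slopes of its nilpotent radical exceed $2g-2$. This has two consequences.

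First, every Higgs field preserves the reduction. Therefore $T^*U$ is the union of the Harder--Narasimhan strata of type $\leq\mu$ in the stack $\Hg=T^*\Bun_G$. In particular, it contains the semistable locus $\Hss$.

Second, $E$ reduces to the Levi subgroup, whose center acts on $\CL_E$ with non-zero weight. For irrational $\kappa$, the complement of $U$ thus carries no twisted D-modules, and
\begin{equation}\label{e:irr}
\Dmod_\kappa(\Bun_G)=\Dmod_\kappa(U),\qquad\kappa\notin\BQ.
\end{equation}

\sssec{}
Write $U=Z/H$, with $H$ a general linear group and $Z$ smooth and quasi-projective. The stack $\Bun_G$ is good \cite[Sect.~2.1]{BD}, so the components of the moment map on $T^*Z$ form a regular sequence.

Consequently, for a vector bundle $V$ on $U$, the induced D-module $\ind(V)$ lies in the heart. It has a filtration whose associated graded is the pull-back of $V$ to $T^*U$, and
$$\RHom(\ind(V),M)=R\Gamma(U,V^\vee\otimes M).$$
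These objects are compact generators. The same formula holds in the derived category of strongly equivariant D-modules on $Z$, so we may compute with bounded complexes of such modules.

Verdier duality $\BD$ identifies $\Dmod_\kappa(U)^\vee$ with $\Dmod_{-\kappa}(U)$. We normalize it by $\BD\ind(V)=\ind(V^\vee)$. The Rees module of a filtered module $M$ is denoted $M^\natural$, and its parameter $t$.

\ssec{The Hitchin map}

\sssec{}
Let $B=\bigoplus_iH^0(X,\Omega^{d_i})$ be the Hitchin base. It has dimension $N$. Let $\fm\subset\CO(B)$ be the ideal of the origin. The stack $\Hss$ has a good moduli space, projective over $B$, to which a power of $\CL$ descends as an ample bundle \cite{Fal}.

Let $B^\circ$ be the locus of sections transversal to the discriminant, and $\Hg^\circ\subset\Hss$ its preimage. The geometric fibers of $\Hg^\circ\to B^\circ$ are disjoint unions of stacks $P\times\on{pt}/Z_G$, with $P$ an abelian variety.

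\begin{prop}\label{p:coh}
Let $R$ be a non-negatively filtered algebra with $\gr R$ commutative and finitely generated. Let $\CE$ be a coherent $\CO_{T^*U}\otimes R$-module.

\smallskip
\noindent{\em(a)} The groups $H^j(T^*U,\CE)$ are finitely generated over $\CO(B)\otimes R$.

\smallskip
\noindent{\em(b)} For $m\gg0$ we have $H^j(T^*U,\CE\otimes\CL^m)=H^j(\Hss,\CE\otimes\CL^m)$, and these groups vanish for $j>0$.
\end{prop}

\begin{proof}
This is the argument of Teleman--Woodward \cite{TW}; see \cite{HL} for the stratification of $\Hg$. By passing to the associated graded we may take $R$ commutative. On $\Hss$, finite generation and vanishing follow from Serre's theorems on the moduli space.

It remains to treat local cohomology along the finitely many unstable strata. If $I$ is the ideal of a stratum, this is built from the groups $\on{Ext}^j(I^n/I^{n+1},\CE\otimes\CL^m)$, and only a bounded range of $j$ matters. Each group is finitely generated, since it is computed on the center of the stratum, which is a stack of semistable Higgs bundles for a Levi subgroup. The cocharacter defining the stratum acts on the normal directions and on $\CL$ with weights of the same sign. As $\bigoplus I^n/I^{n+1}$ is finitely generated, the groups vanish once $n+m$ is large.
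\end{proof}

\ssec{Resolutions}

\sssec{}
A coherent D-module on $U$ is \emph{negligible} if its singular support misses the generic Hitchin fiber. An arbitrary D-module is negligible if its coherent submodules are. Negligible modules form a Serre subcategory.

Fix a point of $X$ and a representation of $G$ containing every character of $Z_G$. Let $V_0$ be the resulting bundle on $\Bun_G$, and put
$$V_m=V_0\otimes\CL^m,\qquad\CP_m=\ind(V_m).$$

\begin{lem}\label{l:res}
Given $V$, $m_0$ and $e>0$, there is a filtered complex
$$C=[\ind(V)\to C^1\to\dots\to C^e]$$
in which each $C^j$ is a finite sum of modules $\CP_m$ with $m\geq m_0$ and shifted filtrations, such that $\gr C|_{\Hg^\circ}$ has cohomology only in degree $e$.
\end{lem}

\begin{proof}
We construct $\BD C$ as a partial left resolution of $\ind(V^\vee)^\natural$. Let $M$ be a coherent Rees module without $t$-torsion. By Proposition~\ref{p:coh}, for $m\gg0$ the sections of $(M/t)\otimes V_m$ lift to $M\otimes V_m$. They give a map $Q\to M$, with $Q$ a finite sum of shifts of $\ind(V_m^\vee)^\natural$, whose cokernel $T$ satisfies $(T/t)|_{\Hg^\circ}=0$.

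The kernel of $t$ on $T$ has a finite filtration by subquotients of $T/t$, so it also vanishes on $\Hg^\circ$. If $M_1$ is the kernel of $Q\to M$, the sequence
$$0\to M_1/t\to Q/t\to M/t\to0$$
is therefore exact on $\Hg^\circ$. Repeat with $M_1$, stop after $e$ steps, and dualize.
\end{proof}

\section{The kernel of an equivalence}\label{s:kernel}

\ssec{Admissible functors}

\sssec{}
A continuous functor $F:\Dmod_\kappa(U)\to\Dmod_{\kappa'}(U')$ is given by a kernel $\CK$ on $U\times U'$. For compact $M$ we have $F(M)=\RHom_U(\BD M,\CK)$, so that
$$F(\ind(V))=R\Gamma(U,V\otimes\CK).$$
We call $F$ \emph{admissible} if both $F$ and its dual preserve compactness.

In that case $\CK$ is a bounded coherent complex. Indeed, let $S\to U$ be a chart. The direct image of $\omega_S$ along the graph $S\to S\times U$ is holonomic and safe, hence compact \cite{DG1}. The functor $\Id\otimes F$ preserves compactness and takes this object to $\CK|_{S\times U'}$.

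\begin{lem}\label{l:chain}
Given $\Phi$, there are truncations $U_0\subset U_2$ of $\Bun_G$ and $U_1\subset U_3$ of $\Bun_{G'}$, and admissible functors $F_i$ from $U_i$ to $U_{i-1}$, such that $F_1F_2$ and $F_2F_3$ are the restriction functors.
\end{lem}

\begin{proof}
Fix a truncation $U'$ with a chart $S'$. The functor $\Phi^{-1}j'_!$ preserves compactness, so its kernel becomes compact over $S'$. It therefore takes values in $j_!\Dmod_\kappa(U)$ for all large $U$.

Passing to right adjoints, we get $j'^*\Phi\simeq Fj^*$, where $F=j'^*\Phi j_!$. This functor preserves compactness. It has the left adjoint $j^*\Phi^{-1}j'_!$, so its dual has a continuous right adjoint and preserves compactness too. Now apply this construction to $\Phi^{-1}$, $\Phi$ and $\Phi^{-1}$ in turn.
\end{proof}

\ssec{Nilpotence}

\sssec{}
Let $F$ be admissible, and let $\CF$ be a cohomology sheaf of $\CK$. Choose an $\CO$-coherent generating subsheaf, and filter $\CF$ by the order of differential operators \emph{along $U$ only}. The associated graded $\gr^U\CF$ is a sheaf on $T^*U\times U'$ which is a D-module in the second variable.

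\begin{prop}\label{p:nilp}
A power of $\fm$ annihilates the restriction of $\gr^U\CF$ to $\Hss\times U'$. The same holds with the two factors interchanged.
\end{prop}

\begin{proof}
Work on a chart of $U'$, with ring of twisted differential operators $R$. Fix a vector bundle $V$. For $m\gg0$, Proposition~\ref{p:coh}(b) shows that $\gr^U\CF\otimes V\otimes\CL^m$ has no higher cohomology. Hence neither does $\CF\otimes V\otimes\CL^m$, and the module
$$Q=\Gamma(U,\CF\otimes V\otimes\CL^m)$$
satisfies
\begin{equation}\label{e:Q}
\gr Q=R\Gamma(\Hss,\gr^U\CF\otimes V\otimes\CL^m).
\end{equation}
This holds for all cohomology sheaves of $\CK$ at once. Thus $Q$ is a cohomology module of $F(\ind(V\otimes\CL^m))$, and so is finitely generated over $R$. Its filtration is by $R$-submodules, so it is finite. It follows that $\fm$ acts nilpotently on \eqref{e:Q}.

For a suitable $V$ and large $m$, the sections \eqref{e:Q} generate $\gr^U\CF$ over $\Hss$. This proves the first assertion. The second is the first for the dual functor.
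\end{proof}

\ssec{A growth estimate}

\begin{prop}\label{p:growth}
Let $F$ be admissible, with $\CK$ in degrees $\geq a$.

\smallskip
\noindent{\em(a)} If $N<N'$, then $F(M)$ has negligible cohomology for every compact $M$.

\smallskip
\noindent{\em(b)} If $N=N'$ and $C$ is as in Lemma~\ref{l:res}, then $\CH^j(F(C))$ is negligible for $j<e+a$.
\end{prop}

\begin{proof}
In case (a) put $C=\ind(V)$. It suffices to show, for each cohomology sheaf $\CF$ of $\CK$, that $\CH^j\RHom_U(\BD C,\CF)$ is negligible. Here $j$ is arbitrary in case (a), and $j<e$ in case (b).

Filter $\CF$ by giving vector fields along $U$ weight $1$ and those along $U'$ weight $w$. We claim that for $w\gg0$ a power of $\fm'$ kills $\gr_w\CF$ on $T^*U\times\Hg'^{\on{ss}}$.

To see this, work on charts, with generators $u_i$ of $\CF$. Take homogeneous generators $\varphi$ of the ideal of the union of the unstable locus and the nilpotent cone in $T^*U'$. By Proposition~\ref{p:nilp}, there is an operator $D$ along $U'$, whose symbol is a power of $\varphi$, with $Du_i=\sum_l D_{il}u_l$ and each $D_{il}$ of smaller order than $D$ along $U'$. If $w$ exceeds the orders of all the $D_{il}$ along $U$, then this power of $\varphi$ kills $\gr_w\CF$. The claim follows.

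Now put
$$\CM=\CH^j\RHom_U(\BD C^\natural,\CF^\natural),\qquad\CE=H^j(T^*U,\gr C\otimes\gr_w\CF).$$
Then $\CM$ is a Rees module on $U'$ with grading bounded below, and $\CM/t\CM\subset\CE$. By Proposition~\ref{p:coh}(a), the sheaf $\CE$ is coherent on $B\times T^*U'$. In case (b) it vanishes over $B^\circ$.

By Proposition~\ref{p:coh} and the claim, $\Gamma(\CE\otimes V'_m)$ is finitely generated over $\CO(B)$ for $m\gg0$. Its support has dimension $<N'$ in both cases. Summing over degrees, we obtain
$$\dim\Gamma(U',\CM_i\otimes V'_m)=O(i^{N'-1}).$$

Any coherent submodule $M$ of $\CH^j\RHom_U(\BD C,\CF)$ has a good filtration whose Rees module embeds in $\CM$: lift generators and multiply by a large power of $t$. If $M$ were not negligible, then for $m\gg0$ the sheaf $\gr M\otimes V'_m$ would have no higher cohomology, and its sections would have support $B'$. The dimensions above would then grow at least like $i^{N'}$, a contradiction.
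\end{proof}

\begin{cor}\label{c:N}
In the situation of Theorem~\ref{t:main} we have $N=N'$.
\end{cor}

\begin{proof}
By Lemma~\ref{l:chain}, each of $F_1$ and $F_2$ takes some compact object to $\ind(\CO)$, which is not negligible. Apply Proposition~\ref{p:growth}(a) to both.
\end{proof}

\section{Reduction modulo $p$}\label{s:p}

\ssec{The generic fiber}

\sssec{}
Let $A\subset\BC$ be a finitely generated ring containing $\kappa$ and $\kappa'$, over which the curves and truncations are defined. Any finite diagram of coherent equivariant modules with good filtrations has a model over $A$, after enlarging $A$. By generic freeness, we may take the models and their associated graded modules flat. We will enlarge $A$ finitely many times without comment. In particular, we invert any finite set of primes that we need to.

A \emph{point} will mean a homomorphism $A\to\BF_p$. By Chebotarev's theorem, points exist however $A$ is enlarged. We put $k=\overline\BF_p$. Since all our stacks are defined over $\BF_p$, we identify them with their Frobenius twists.

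\sssec{}
Given a point, choose $n\in\BZ$ with
$$\ell:=2h^\vee n\equiv\kappa\pmod p.$$
Tensoring by $\CL^{-n}$ takes the reduction of a module of level $\kappa$ to a module over crystalline differential operators on half-forms. By means of the $p$-curvature, such a module localizes over $T^*U$.

Over $\Hg^\circ$, taking invariants under the Frobenius kernel of $H$ identifies these modules with modules over an Azumaya algebra $\CA$ of rank $p^{2N}$. Its Brauer class is the one attached to the Liouville form. See \cite{BFG}, \cite[Sect.~3]{BB} and \cite[Appendix B]{CZ}.

Let $\eta$ be the generic point of $B_k$, and $\bC_\eta$ the bounded derived category of coherent $\CA$-modules on $\Hg_\eta$. A coherent complex $M$ with a model gives an object $M_\eta\in\bC_\eta$. The category $\bC_\eta$ is a direct sum, over connected components and characters of $Z_G$, of twisted derived categories of torsors under an abelian variety.

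\sssec{}\label{sss:rees}
If $M$ has a good filtration, the same construction applied to $M^\natural$ gives a $\BG_m$-equivariant coherent family over $\BA^1$. Its fiber at $t=1$ is the above $\CA$-module, and its fiber at $t=0$ is $\on{Fr}_*(\gr M\otimes\CL^{-n})$.

As $\Hg^\circ$ is proper over $B^\circ$, it follows that $M_\eta=0$ if $M$ is negligible. Likewise, for $C$ as in Lemma~\ref{l:res}, the complex $C_\eta$ has cohomology only in degree $e$.

\ssec{Chern characters}

Let $P$ be the coarse space of a component of the geometric generic fiber, and $\theta$ the class of $\CL$ on it. Chern characters are taken modulo numerical equivalence.

\begin{lem}\label{l:ch}
The algebra $\CA|_P$ splits. For a suitable splitting, the sheaf on $P$ corresponding to $M_\eta$ satisfies, for each central character,
$$\ch_j(M_\eta)=p^{N-j}\ch_j(\gr M\otimes\CL^{-n}|_P).$$
\end{lem}

\begin{proof}
The Brauer class attached to a one-form vanishes if the form is in the image of $1-\on{Car}$ on closed forms, where $\on{Car}$ is the Cartier operator. On an abelian variety over an algebraically closed field this map is onto. So $\CA$ splits on every geometric fiber of $\Hg^\circ$.

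For coherent $\CE$, the restriction of $\on{Fr}_*\CE$ to $P$ has $p^N$ times the class of the Frobenius direct image of $\CE|_P$. Hence its $\ch_j$ is $p^{2N-j}\ch_j(\CE|_P)$. By \ref{sss:rees}, it remains to find a splitting bundle $\CS$ with $\ch(\CS)=p^N$.

For any splitting bundle, the same computation gives $\ch(\CS)\ch(\CS^\vee)=\ch(\CA)=p^{2N}$. Pull $\CA$ back along the scaling map $P\times\BG_m\to\Hg^\circ$. The Brauer group of a smooth variety embeds in that of its function field, so the pull-back splits after replacing $\BG_m$ by a smooth connected finite cover. Thus there are splitting bundles with equal Chern characters at the scalars $1$ and $-1$.

Transposition of operators on half-forms identifies $(-1)^*\CA$ with $\CA^{\on{op}}$. Therefore $\ch(\CS)=\ch(\CS^\vee)e^\lambda$ for some $\lambda\in\on{NS}(P)$, and so $\ch(\CS)=p^Ne^{\lambda/2}$. Since $c_1(\CS)$ is integral and $p$ is odd, $\lambda$ is divisible by $2$. Twist $\CS$ by $-\lambda/2$.
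\end{proof}

\sssec{}\label{sss:Pm}
On a Hitchin fiber unramified at the chosen point of $X$, the bundle $V_0$ is a sum of multiplicative line bundles. These are numerically trivial. So on each summand, $\ch((\CP_m)_\eta)$ is a positive multiple of $e^{(m-n)\theta/p}$.

\ssec{Reducing an admissible functor}

From now on $N=N'$. Let $F$ be admissible, and fix a model of $\CK$.

\begin{lem}\label{l:supp}
The support of $\CK_k$ in $\Hss\times\Hg'^{\on{ss}}$ lies over a closed subset $\Sigma\subset B_k\times B'_k$ which is finite over both factors.
\end{lem}

\begin{proof}
Consider the Rees module of $\CF_k$ for the filtration along $U$. Its support in $\BA^1\times\Hss\times T^*U'$ has closed image in $\BA^1\times B\times T^*U'$, because $\Hss\to B$ is universally closed. This image is stable under scaling of $\BA^1\times B$. By Proposition~\ref{p:nilp}, its fiber at $t=0$ lies over $0\in B$. So it is finite over $\BA^1\times T^*U'$.

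Set $t=1$, restrict to $\Hg'^{\on{ss}}$, and project to $B\times B'$. The result is closed, affine and universally closed over $B'$, hence finite over $B'$. The other factor is symmetric.
\end{proof}

\sssec{}
A point of $\Sigma$ is generic in $B$ exactly when it is generic in $B'$. The restriction $\CK_\eta$ of $\CK_k$ to $\Hg_\eta\times\Hg'_{\eta'}$ has proper support over both factors. It defines a $k$-linear functor
$$F_\eta:\bC_\eta\to\bC'_{\eta'}.$$

Let $S$ be a smooth affine scheme with a twisting, and let $M$ be a compact object on $S\times U$. The formula
$$(\Id\otimes F)(M)=\RHom_{S\times U}(\BD M,D_S\boxtimes\CK)$$
makes sense over $A$ and commutes with flat base change. Its cohomology over $A$ need not be coherent, but it receives a map from a coherent model of the cohomology over $\BC$. Reducing modulo $p$ and restricting to the generic fibers, we get maps
\begin{equation}\label{e:comp}
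\CH^j\big((\Id\otimes F)(M)\big)_{\eta'}\to\CH^j\big((\Id\otimes F_\eta)(M_\eta)\big).
\end{equation}
They are compatible with any given morphism or exact triangle, once $A$ is large enough.

\begin{prop}\label{p:comp}
For a given $M$, after enlarging $A$, the maps \eqref{e:comp} are isomorphisms at every point.
\end{prop}

\begin{proof}
The objects with this property form a thick subcategory. So we may assume that $S$ is a point and $M=\ind(V)$.

\medskip
\noindent{\it Step 1: $M=\CP_m$ with $m\gg0$.} Let $\CF$ and $Q$ be as in the proof of Proposition~\ref{p:nilp}, with $V=V_0$, over a chart $S'$ of $U'$.

The isomorphism \eqref{e:Q} persists modulo $p$. Indeed, the higher $H$-cohomology of a finitely generated equivariant module over a finitely generated commutative $A$-algebra is killed by a non-zero integer \cite[Theorem 33]{FvdK}. After passing to $\gr R$, this reduces the assertion to generic base change on the moduli space, which is projective over $B$.

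Now consider the map
$$Q_k^\natural\to R\Gamma(\Hss,\CF_k^\natural\otimes V_m),$$
where the restriction to $\Hss$ is made by means of the $p$-curvature. The cohomology modules on the right are finitely generated over $k[t]\otimes\CO(B\times T^*S')$, by \cite{TvdK} and projectivity. In particular, their gradings are bounded below. The map is an isomorphism modulo $t$, so it is an isomorphism.

Set $t=1$ and localize at $\eta'$. By Lemma~\ref{l:supp}, only $\Hg_\eta$ contributes to the right side. So the functor with kernel $\CF_\eta$ takes $(\CP_m)_\eta$ to $Q_{\eta'}$, in degree zero. As this holds for each cohomology sheaf of $\CK$, the maps \eqref{e:comp} are isomorphisms.

\medskip
\noindent{\it Step 2: arbitrary $V$.} Choose $C$ as in Lemma~\ref{l:res}, with $m_0$ large enough for Step 1. Let $\CK$ lie in degrees $\geq a$. For $M=C$ and $j<e+a$, the left side of \eqref{e:comp} vanishes by Proposition~\ref{p:growth}(b) and \ref{sss:rees}. The right side vanishes because $C_\eta$ lies in degree $e$.

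By Step 1 and the five lemma, \eqref{e:comp} is an isomorphism for $M=\ind(V)$ and $j<e+a-1$. Both sides vanish above a degree independent of $e$ and $p$, so it suffices to take $e$ large.
\end{proof}

\begin{lem}\label{l:id}
If $F$ is the identity or a restriction functor, then $F_\eta\simeq\Id$.
\end{lem}

\begin{proof}
Over $A$, the functor is represented by the module induced from $\Delta_*\CO$ in one variable. This module need not be coherent, but our model of $\CK$ maps to it. We get a map from the sheaf $\CK_\eta$ to the diagonal bimodule $\CA$, and hence a natural transformation $F_\eta\to\Id$. Its composition with \eqref{e:comp} is the identity. So we may assume that it is an isomorphism on $(\CP_m)_\eta$ for $N+1$ values of $m$.

On sheaves supported on the diagonal, tensoring with $(\CP_m)_\eta$ and projecting is exact and faithful. Hence $\CK_\eta\to\CA$ is surjective. Its kernel $\CK_0$ defines a functor that kills these $N+1$ objects.

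Suppose that $\CK_0\neq0$, and localize at a generic point of the projection of its support to the target. By \ref{sss:Pm}, the alternating sum of the lengths of the cohomology of the image of $(\CP_m)_\eta$ is a Hilbert polynomial, evaluated at $(m-n)/p$. This polynomial is non-zero and has degree $\leq N$, a contradiction.
\end{proof}

\ssec{Reducing the equivalence}

\begin{thm}\label{t:red}
Let $F=F_2$ be as in Lemma~\ref{l:chain}. Then $F_\eta$ is an equivalence. On each summand of $\bC_\eta$ it is linear with respect to an isomorphism of varieties $\psi:B_k\to B'_k$. In particular, it induces an equivalence
$$D^b(P)\simeq D^b(P')$$
over an algebraic closure of $k(B)\simeq k(B')$.
\end{thm}

\begin{proof}
Let $S\to U_2$ be a chart. Decompose the kernel of $F_2$ according to the central character on $U_2$, pull it back to $S\times U_1$, and apply Proposition~\ref{p:comp} for $F_1$. By Lemma~\ref{l:id}, the kernel of $F_{1,\eta}F_{2,\eta}$ is a sheaf which is smooth-locally isomorphic to the diagonal bimodule, compatibly with central characters. So it is a line bundle on the diagonal, and $F_{1,\eta}F_{2,\eta}$ is an equivalence. The same holds for $F_{2,\eta}F_{3,\eta}$. Hence $F_\eta$ is an equivalence.

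Each summand of $\bC_\eta$ has no negative Hochschild cohomology, and its center is the field $k(B)$. So $F_\eta$ matches the summands, and on each it is linear for an isomorphism $k(B)\simeq k(B')$. Up to the action of $-1$ on $B$, the closure of the graph of this birational map lies in $\Sigma$. It is thus finite and birational over both $B_k$ and $B'_k$, so it is the graph of an isomorphism. The last assertion follows from Lemma~\ref{l:ch}.
\end{proof}

\sssec{}\label{sss:orlov}
Fix the summand of the neutral component and the trivial central character. We use the following results of Orlov \cite[Sects.~2 and 3]{Or}, which hold in any characteristic. The kernel of an equivalence $D^b(P)\simeq D^b(P')$ is a shift of a sheaf. The equivalence determines an isometric isomorphism
\begin{equation}\label{e:f}
f:P\times\widehat P\to P'\times\widehat P',
\end{equation}
by which it intertwines the actions through translation and tensoring.

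\section{Recovering the curve}\label{s:curve}

\ssec{Variation of the Hitchin fibers}

\sssec{}
Let $\fc=\mathfrak t/W$, and let $\fd\in\CO(\fc)$ be the discriminant. It is the product of irreducible factors $\fd_c$, one for each root length $c$. The Coxeter number $h$ is the largest degree $d_i$, and it occurs once. As a polynomial in the invariant of degree $h$, the factor $\fd_c$ is monic of degree $l_c$, the number of simple roots of length $c$. The vector fields on $\fc$ tangent to $\{\fd=0\}$ form a free module with generators of degrees $d_i-2$. For these facts see \cite{Sa}.

\begin{lem}\label{l:var}
The general fibers of the period map $a\mapsto(P_a,\theta)$ are finite unions of $\BG_m$-orbits.
\end{lem}

\begin{proof}
It is enough to show, over $\BC$, that the kernel of the differential at a general $a$ is a line. Put $\fc_X=\bigoplus\Omega^{d_i}$. For a zero $x$ of $\fd(a)$ and $v\in H^0(\fc_X)$, let $\xi_x(v)=d\fd_{a(x)}(v(x))$. By the Balduzzi--Pantev formula (see \cite[Theorem B]{BrD}), the differential is the cubic form
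$$(u,v,w)\mapsto\sum_xc_x\,\xi_x(u)\xi_x(v)\xi_x(w),\qquad c_x\neq0.$$
The description of tangent vector fields gives an exact sequence
$$0\to\bigoplus_i\Omega^{2-d_i}\to\fc_X\xrightarrow{(\xi_x)}\bigoplus_x\BC_x\to0.$$
Since $H^1(\Omega^{h+2-d_i})=0$, the space $H^0(\fc_X\otimes\Omega^h)$ surjects onto $\bigoplus\BC_x$. By Mumford's theorem on multiplication of sections, this space is spanned by the products $vw$ with $v\in H^0(\fc_X)$ and $w\in H^0(\Omega^h)$. For such $w$ and general $a$, the number $\xi_x(w)$ is a non-zero multiple of $w(x)$.

So if $u$ is in the kernel, all $\xi_x(u)$ vanish. Then $u$ lies in $\bigoplus H^0(\Omega^{2-d_i})$, which is a line.
\end{proof}

\begin{cor}\label{c:hom}
The isomorphism $\psi$ is $\BG_m$-equivariant. Hence $g=g'$, and $\fg'$ is isomorphic to $\fg$ or to $\check\fg$.
\end{cor}

\begin{proof}
By \eqref{e:f}, the isomorphism class of $P'\times\widehat P'$ is generically constant along the image of a general orbit. Up to isomorphism, an abelian variety has finitely many direct factors and finitely many polarizations of a given degree. So the period map of $P'$ is constant there, and $\psi$ takes general orbit closures to orbit closures.

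The origin is their only common point, so $\psi(0)=0$. Thus $\psi$ preserves the gradings up to a common factor. The factor is $1$, since the lowest degree is $2$ on both sides. Comparing the dimensions $(2d_i-1)(g-1)$ gives first the genus and then the degrees $d_i$.
\end{proof}

\ssec{Degeneration of the Hitchin fibers}

\sssec{}
For $x\in X$, let $\Delta_{c,x}\subset B$ be the closure of the set of sections that are tangent at $x$ to $\{\fd_c=0\}$, at a smooth point of $\{\fd=0\}$. It is the preimage of a unirational variety under a linear surjection, so it is unirational. Let $\Delta_c=\bigcup_x\Delta_{c,x}$.

Since $g\geq4$, the first jets of a section at two distinct points can be prescribed independently. Hence $\Delta_c$ is an irreducible divisor, whose general point fails to be transversal at exactly one $x$. The other divisors in $B-B^\circ$ consist of sections meeting a stratum of codimension two in $\fc$.

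Put $\epsilon_c=1$ for long roots and $\epsilon_c=r$ for short roots. Put $\vartheta=\theta/2h^\vee$.

\begin{lem}\label{l:toric}
The abelian variety $P$ has good reduction at every divisor other than the $\Delta_c$. At $\Delta_c$, both $P$ and $\widehat P$ have semi-abelian reduction of toric rank one. In suitable generators of the two cocharacter lattices, the quasi-isogeny $\phi_\vartheta:P\to\widehat P$ is multiplication by $\epsilon_c$.
\end{lem}

\begin{proof}
The variety $P_a$ is the neutral component of the moduli of torsors under the regular centralizer $J_a$. By \cite[Sects.~3.7 and 4.8--4.9]{Ng}, the affine part of this group has dimension $\sum_x(\nu_x-\rho_x)/2$ at the points that concern us. Here $\nu_x$ is the order of $\fd(a)$ at $x$, and $\rho_x$ is the codimension of the invariants of the local monodromy in $\mathfrak t$.

A general section through a stratum of codimension two has $\nu_x=2$. Its monodromy is a product of two distinct reflections, so $\rho_x=2$. This gives good reduction.

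At a general tangency we have $\nu_x=2$ and $\rho_x=0$. Locally $J_a$ is the subsheaf of sections $s$ of the constant torus $T$ with $\alpha(s(x))=1$, where $\alpha$ is a root of length $c$. Removing this condition gives an exact sequence
$$1\to J_a\to J_a^+\xrightarrow{\alpha}(\BG_m)_x\to1.$$
The remaining branch points force $H^0(J_a^+)=H^0(J_a)=Z_G$. So $\BG_m$ embeds in $P_a$ as its affine part.

By \cite{DP,CZ}, $\widehat P$ is the Hitchin fiber $\check P$ for $\check G$. Under this identification, the pull-back $\check\iota$ from $\check P$ to $\check T$-bundles on the cameral curve is dual to the norm map $\on{Nm}$ from $T$-bundles to $P$.

Let $b:T\to\check T$ be given by the Killing form, and let $\iota$ be the pull-back for $G$. Riemann--Roch on the cameral curve gives $|W|\phi_\theta=\pm\hat\iota\,b\,\iota$. As $\iota\circ\on{Nm}=\sum_{w\in W}w$, we get $\widehat{\on{Nm}}\circ\phi_\theta=\pm b\,\iota$. Therefore $\pm\phi_\theta$ is the map $P\to\check P$ induced by $b$. Finally, $b(\check\alpha)=2h^\vee\epsilon_c\,\alpha$, so on the two copies of $\BG_m$ this map has degree $2h^\vee\epsilon_c$.
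\end{proof}

\begin{prop}\label{p:curve}
We have $X\simeq X'$. At every point there is a bijection $c\mapsto c'$ of root lengths with $\psi(\Delta_c)=\Delta'_{c'}$. If it takes long to long, then $\fg'\simeq\fg$. Otherwise $\fg'\simeq\check\fg$.
\end{prop}

\begin{proof}
The toric rank of a semi-abelian reduction does not change under finite extensions. So the bijection exists by \eqref{e:f} and Lemma~\ref{l:toric}.

The point of tangency defines a rational map $\Delta_c\dashrightarrow X_k$ with unirational fibers $\Delta_{c,x}$. These fibers admit no non-constant rational maps to $X'_k$. By this and the symmetric statement, $\psi$ induces an isomorphism $X_k\simeq X'_k$, written $x\mapsto x'$, with $\psi(\Delta_{c,x})=\Delta'_{c',x'}$. If $X$ and $X'$ were not isomorphic, we could have enlarged $A$ to exclude this.

Being homogeneous, $\psi$ preserves the fibers of $B\to B/H^0(\Omega^h)$. A general fiber meets $\Delta_{c,x}$ in $l_c$ affine subspaces, one for each root of $\fd_c$ at $x$. So $l_c=l'_{c'}$, which distinguishes $B_n$ from $C_n$. Now apply Corollary~\ref{c:hom}.
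\end{proof}

\section{Recovering the level}\label{s:level}

\ssec{Slopes}

\sssec{}
A class of non-zero rank on $P$ has \emph{slope} $\sigma\in\BQ$ if $c_1/\on{rk}=\sigma\vartheta$. Let $\Lambda_\sigma\subset P\times\widehat P$ be the abelian subvariety given by the graph of $-\sigma\phi_\vartheta$. By taking determinants, one sees that the connected stabilizer of a complex of slope $\sigma$ is contained in $\Lambda_\sigma$.

For each $\sigma$ there is a vector bundle $\CE_\sigma$ which is stabilized by $\Lambda_\sigma$ and whose Chern character is proportional to $e^{\sigma\vartheta}$. If $\sigma\vartheta=(a/q)\theta$, take $\CE_\sigma=[q]_*\CL^{aq}$.

\sssec{}
Let $M_m$ be the module $\ind(\CL^m)$ on the neutral component, and put $x_m=2h^\vee m$. By Lemma~\ref{l:ch}, the class of $(M_m)_\eta$ is proportional to that of $\CE_{\sigma_m}$, where
$$\sigma_m=(x_m-\ell)/p.$$

The inverse of our equivalence takes a general skyscraper sheaf to a shift of a non-zero sheaf, by \ref{sss:orlov}. The rank of $F_\eta((M_m)_\eta)$ is therefore given by a Hilbert polynomial. So it is non-zero for at least three $m\in\{0,\dots,N+2\}$.

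By Proposition~\ref{p:comp} and Lemma~\ref{l:ch}, this rank is $p^N$ times the rank of the class $\sum_j(-1)^j[\gr\CH^jF(M_m)]$, which is defined over $\BC$. So we can fix the three values of $m$ independently of the point.

The rational Picard group of each component of $\Hg'^\circ$ is spanned by $\CL'$. Indeed, away from codimension two this stack is open in a vector bundle over an open part of $\Bun_{G'}$ \cite[Theorem II.6]{Fal}, and the components of $\Bun_{G'}$ have Picard rank one \cite{BH}. So the above class has a slope $x'_m\in\BQ$, again independent of the point. By Lemma~\ref{l:ch}, the slope of $F_\eta((M_m)_\eta)$ is
$$\sigma'_m=(x'_m-\ell')/p.$$
The image of $\CE_{\sigma_m}$ has the same slope. Comparing dimensions, we conclude that
\begin{equation}\label{e:three}
f(\Lambda_{\sigma_m})=\Lambda'_{\sigma'_m}
\end{equation}
for the three values of $m$.

\begin{prop}\label{p:matrix}
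There is a matrix $\gamma_p$ with $\sigma'_m=\gamma_p(\sigma_m)$ for these three values. It lies in $\Gamma_0(r)$ if $c\mapsto c'$ takes long to long, and in $S_r\Gamma_0(r)$ otherwise.
\end{prop}

\begin{proof}
Up to isogeny, identify $P\times\widehat P$ with $P\otimes\BQ^2$ so that $\Lambda_\sigma=P\otimes(1,\sigma)$. Choose $\gamma_p\in GL_2(\BQ)$ taking the three lines $(1,\sigma_m)$ to the lines $(1,\sigma'_m)$.

A morphism $P\otimes\BQ^2\to P'\otimes\BQ^2$ that preserves three distinct lines has the form $u\otimes\on{id}$. So \eqref{e:three} gives $f=u\otimes\gamma_p$ for a quasi-isogeny $u$. The condition that $f$ is isometric reads $\det(\gamma_p)\,u^*\vartheta'=\vartheta$. Hence $\det\gamma_p>0$.

At $\Delta_c$, the toric part of the reduction of $P\times\widehat P$ has cocharacter lattice $\BZ^2$. By Lemma~\ref{l:toric}, $\Lambda_\sigma$ gives the line through $(1,\epsilon_c\sigma)$ in it, for a suitable choice of signs. The isomorphism $f$ identifies this lattice with its counterpart at $\Delta'_{c'}$. So for each $c$ the transformation
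$$\epsilon_c\sigma\mapsto\epsilon_{c'}\gamma_p(\sigma)$$
belongs to $PSL_2(\BZ)$.

Suppose that lengths are preserved. Then $\gamma_p$ and its conjugate by $\sigma\mapsto r\sigma$ both lie in $PSL_2(\BZ)$. This means that $\gamma_p\in\Gamma_0(r)$, after rescaling. If lengths are interchanged, the same two conditions hold for $S_r^{-1}\gamma_p$.
\end{proof}

\ssec{Proof of Theorem~\ref{t:main}}

\sssec{}
By Proposition~\ref{p:curve}, it remains to compare the levels. Let $\gamma\in PGL_2(\BQ)$ be the element with $\gamma(x_m)=x'_m$ for our three values of $m$. It does not depend on the point. It has finitely many representatives of determinant $1$ or $r$, and we invert their denominators in $A$.

For each representative $\left(\begin{smallmatrix}a_0&b_0\\c_0&d_0\end{smallmatrix}\right)$, consider the element
\begin{equation}\label{e:last}
a_0\kappa+b_0-\kappa'(c_0\kappa+d_0)\in A.
\end{equation}
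If it is non-zero, we invert it as well.

\sssec{}
Now choose a point, and write $\gamma_p(\sigma)=(a\sigma+b)/(c\sigma+d)$ with the matrix of Proposition~\ref{p:matrix}. The formulas for $\sigma_m$ and $\sigma'_m$ show that $\gamma$ is represented by
$$\begin{pmatrix}1&\ell'\\0&1\end{pmatrix}
\begin{pmatrix}a&pb\\c/p&d\end{pmatrix}
\begin{pmatrix}1&-\ell\\0&1\end{pmatrix}.$$
This product has determinant $1$ or $r$, so it is integral at $p$. Hence $p$ divides $c$. As $p$ is prime to $r$, the product lies in the same set, $\Gamma_0(r)$ or $S_r\Gamma_0(r)$, as $\gamma_p$.

Modulo $p$, the product takes the column $(\ell,1)$ to a multiple of $(\ell',1)$. Since $\ell\equiv\kappa$ and $\ell'\equiv\kappa'$, the element \eqref{e:last} vanishes at our point. So it was not inverted, and it is zero. Thus $\kappa'=\gamma(\kappa)$. By Propositions~\ref{p:curve} and \ref{p:matrix}, the two possibilities for $\gamma$ match the two possibilities for $\fg'$. \qed

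\ssec{Proofs of the corollaries}

\sssec{Proof of Corollary~\ref{c:class}}
These groups are self-dual and are determined by their Lie algebras. So necessity follows from Theorem~\ref{t:main}. Conversely, tensoring by the generator of $\on{Pic}(\Bun_G)$ realizes $\kappa\mapsto\kappa+1$, and \eqref{e:S} realizes $\kappa\mapsto-1/r\kappa$. \qed

\sssec{Proof of Corollary~\ref{c:dual}}
By \eqref{e:irr} and Verdier duality, the dual category is $\Dmod_{-\kappa}(\Bun_G)$. If the two are equivalent, Theorem~\ref{t:main} shows that $\kappa$ is fixed by an integer matrix of negative determinant. So $\kappa$ is real quadratic.

For $E_8$, Corollary~\ref{c:class} shows that self-duality holds exactly when $\kappa$ is fixed by an integer matrix of determinant $-1$. Such matrices are those of multiplication on $\BZ+\BZ\kappa$ by the units of norm $-1$. \qed

\end{document}
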